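\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled]{algorithm2e}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\lead}{lead}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\vol}{vol}

\title{Crossing the Linear Barrier:\\ Robust Hypergraph Sparsifiers for Adaptive Updates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
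A hypergraph sparsifier is a small reweighted set of hyperedges that preserves every cut, and more generally the spectral energy, within a factor $1\pm\eps$. Sparsifiers can be maintained quickly under insertions and deletions that are fixed in advance. When the updates may \emph{depend on the sparsifier}, fast algorithms are known only for graphs. Already for hyperedges of size three, the best update time we are aware of is about linear in the number $n$ of vertices.

We give an algorithm that crosses this \emph{linear barrier}. For every constant $\eps$ and hyperedges of polylogarithmic size, it maintains a spectral sparsifier with $\tilde O(n)$ hyperedges in amortized time $2^{O((\log\log n)^2)}$ per update. The adversary may see all past random choices. Our method uses per-key participation budgets resembling those of robust cardinality sketches. Its new ingredient is that a key which exceeds its budget is deactivated only \emph{partially}, at a rate close to that of its neighbors.
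\end{abstract}

\section{Introduction}

Many computations on a large network depend only on its cuts or its Laplacian. They can be run on a much smaller network, called a sparsifier, at a small loss in accuracy \cite{BK96,ST11}.

Hypergraph sparsifiers do the same for networks whose edges join groups of vertices \cite{KK15,SY19}. Let $G$ be a hypergraph on $[n]$ with weights $w_e$ and \emph{rank} $r$, meaning that hyperedges have at most $r$ vertices. The \emph{energy} of $x\in\R^n$ is
\[
Q_G(x)=\sum_{e\in G}w_e\diam_e(x)^2,\qquad \diam_e(x)=\max_{u,v\in e}|x_u-x_v| .
\]
When $x$ is the indicator of a set, $Q_G(x)$ is the weight of the corresponding cut. An \emph{$\eps$-sparsifier} is a reweighted sub-hypergraph $H$ with $Q_H(x)\in(1\pm\eps)Q_G(x)$ for all $x$. Every hypergraph has one with $O(\eps^{-2}n\log n\log r)$ hyperedges \cite{Lee23,JLS23}.

In the dynamic problem, hyperedges are inserted and deleted, and $H$ must be kept up to date. Abraham et al.\ \cite{ADK16} achieved polylogarithmic update time for graphs. Khanna, Li and Putterman \cite{KLP25} and Goranci and Momeni \cite{GM25} extended this to hypergraphs, with update time $\poly(r,\log n,1/\eps)$ on instances of polynomial size. These algorithms sample hyperedges at random. Their analyses require an \emph{oblivious} adversary, whose updates are independent of the sample.

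\subsection{The adaptive setting}

An \emph{adaptive} adversary chooses each update after looking at the current sparsifier. This is the relevant model when the data structure runs inside another algorithm that acts on its output. It is a hard model for sampling, since the output reveals exactly which hyperedges were sampled and the adversary is free to delete them.

\textbf{Graphs.} Bernstein et al.\ \cite{BBP22} gave the first fast adaptive algorithms, with polylogarithmic approximation for polylogarithmic update time. Meierhans, Probst Gutenberg and Saranurak \cite{MPS25} made the time bounds worst-case. Very recently, approximation $1\pm\eps$ was obtained with $\poly(\log n,1/\eps)$ amortized update time \cite{ASR26}.

\textbf{Hypergraphs.} These results do not apply to hypergraphs. Replacing each hyperedge by a clique distorts the energy, and a sample of clique edges is not a set of hyperedges. One can use a sparsification tree \cite{EGIN97} and, after each update, recompute one root-to-leaf path with fresh randomness. This tolerates an adaptive adversary, but it costs $n\cdot\poly(r,\log n,1/\eps)$ time per update. We know of no better bound for any rank $r\ge3$ and small constant $\eps$, and we call this the \emph{linear barrier}.

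\subsection{Per-key participation}

Cohen, Singhal and Stemmer \cite{CSS25} overcame a barrier for cardinality sketches by changing the unit of accounting. Earlier analyses charged every adaptive query to the whole sketch. They charge it only to the keys that participate in it. Their tracking estimator keeps a counter for each key, deactivates a key whose counter reaches a budget, and stays accurate while deactivated keys make up a small part of a query.

The sparsification tree also charges every update to the whole structure, whereas our accounting, like theirs, is per key. Let the keys be the vertices. A key whose part of the sample has changed too much is deactivated: its sampled hyperedges are discarded and new ones are drawn.

Two difficulties arise. First, \cite{CSS25} hide their randomness with differential privacy, while our sample is public. Second, deactivating one key harms others. Suppose that each hyperedge $\{u,v,z\}$ with $u,v$ in a set $Y$ has its third vertex $z$ outside $Y$. By provoking deactivations of the third vertices, the adversary can redraw selected hyperedges until the sample misrepresents the structure inside $Y$, even if all degrees look correct. Deactivating $Y$ as well just moves the problem to the neighbors of $Y$.

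\begin{question}\label{q:main}
Can a $(1\pm\eps)$-sparsifier of a hypergraph, of near-linear size, be maintained against an adaptive adversary in $n^{o(1)}$ time per update, even for rank three and constant $\eps$?
\end{question}

\subsection{Results Overview}

The answer to Question~\ref{q:main} is yes. Suppose that the weights and the number of updates are polynomially bounded and that $\eps\ge1/n$. We maintain an $\eps$-sparsifier with $n\eps^{-2}\poly(r,\log n)$ hyperedges in amortized update time
\[
\Big(\frac{r\log n}{\eps}\Big)^{O(\eps^{-1}\log(\eps^{-1}\log n))}.
\]
For constant $\eps$ and polylogarithmic $r$ this is $2^{O((\log\log n)^2)}$. For any constants $\eps,a>0$, a different parameter choice gives update time $n^{a}r^{O(1)}$. These bounds are not polylogarithmic and are exponential in $1/\eps$, so for graphs the algorithm of \cite{ASR26} is faster.

\textbf{Partial deactivation (Section~\ref{sec:refresh}).} We give each key $v$ a rate $f(v)\in[0,1]$ and replace roughly an $f(v)$ fraction of its sample by a fresh one. If the rates of most neighbors of $v$ are at most $(1+\delta)f(v)$, the adversary adds only about $\delta f(v)$ to the relative error of $v$. The same step erases an $f(v)$ fraction of the error that $v$ already had. The error therefore stays at $O(\delta)$ instead of accumulating.

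\textbf{Robust sparsifiers.} We use this tool in two steps.
\begin{itemize}
\item \textbf{Basic robust sparsifier (Section~\ref{sec:basic}).} For hypergraphs of bounded degree under deletions, participation counters produce suitable rates. The rates decay geometrically away from the deleted hyperedges, so only a small region is resampled.
\item \textbf{General robust sparsifier (Section~\ref{sec:general}).} An expander decomposition reduces the fully dynamic weighted problem to the basic one. The result covers a wider class of energies, including balanced cuts of directed hypergraphs.
\end{itemize}

\subsection{Additional Related Work}

Differential privacy was introduced as a tool for robust streaming by Hassidim et al.\ \cite{HKM20}, and for dynamic estimation problems by Beimel et al.\ \cite{BKM22}. Local resampling against adaptive adversaries is analyzed by entropy compression in \cite{HMR26,AY26}. Dynamic sparsifiers for directed graphs are studied by Zhao \cite{Zha25}, and for directed hypergraphs by Forster, Goranci and Momeni \cite{FGM25}.

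\textbf{Borrowed ideas.} Our per-key budgets and deactivation resemble those of \cite{CSS25}, whose terminology we use. Resampling at individual vertices, and the reduction to expanders under deletions, come from \cite{BBP22}. Additive hypergraph sparsification and its use on expanders appear in \cite{BST19,KKTY21}, and Lemma~\ref{lem:sample} is a multi-scale rounding argument in their style. Our rebuilding schedules follow \cite{BS80}. Geometrically decaying rates are reminiscent of exponential shifts \cite{MPX13} and of smooth cutoff functions in analysis. What we add is partial deactivation and its per-key analysis.

\section{Preliminaries}

\subsection{The model}

The hypergraph starts empty and receives at most $T$ updates. Hyperedges have between $2$ and $r$ vertices and weights in $[1,W]$, and parallel copies are allowed. The adversary is computationally unbounded and sees all random bits used so far, but not future ones. After each update the algorithm reports the changes to its sparsifier. Arithmetic operations and draws of geometric random variables take unit time. Throughout, $c$ is an arbitrarily large constant on which other constants may depend.

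Each hyperedge $e$ is inserted together with a function $\psi_e:\R^e\to[0,\infty)$ that satisfies
\begin{equation}\label{eq:adm}
\psi_e(\lambda x)=\lambda\psi_e(x)\ \text{ for }\lambda\ge0,\qquad |\psi_e(x)-\psi_e(y)|\le\diam_e(x-y).
\end{equation}
We write $g_e=\psi_e^2$. The main example is $\psi_e=\diam_e$. By \eqref{eq:adm}, $g_e$ does not change when a constant is added to $x$, and $g_e(x)\le4\max_{v\in e}x_v^2$. Our algorithms never evaluate $\psi_e$.

A \emph{$p$-sample} of a set contains each element independently with probability $p$. We use Chernoff bounds and Bernstein's inequality. The latter says that a sum of independent centered variables, each bounded by $A$ and with total variance $V$, exceeds $\sqrt{2V\lambda}+A\lambda$ in absolute value with probability at most $2e^{-\lambda}$.

\subsection{Expander tools}

A graph is a \emph{$\phi$-expander} if every set $Y$ of nodes has at least $\phi\min\{\vol(Y),\vol(\bar Y)\}$ outgoing edges, where $\vol$ is the sum of degrees. By Cheeger's inequality, for every vector $z$ on the nodes of a $\phi$-expander there is $\bar z\in\R$ with
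\begin{equation}\label{eq:cheeger}
\sum_u\deg(u)(z_u-\bar z)^2\le\frac2{\phi^2}\sum_{\text{edges }uu'}(z_u-z_{u'})^2 .
\end{equation}

\begin{theorem}[Decomposition {\cite[Theorem 1.2]{SW19}}]\label{thm:decomp}
Let $\mu\in(0,1)$. Given a graph with $m\le M$ edges, one can partition its nodes into clusters in time $m\poly(\log M/\mu)$ so that the following holds with probability $1-M^{-c}$. At most $\mu m$ edges join different clusters, and every cluster induces a $\phi$-expander, where $\phi=1/\poly(\log M/\mu)$.\footnote{The cited theorem gives $\phi_0=\Omega(\mu/\log^3m)$ with probability that is high in $m$. To get failure probability $M^{-c}$ also for small graphs, count the crossing edges and estimate the spectral gap of each cluster by the power method. Repeat up to $O(\log M)$ times, until the count is small and all gaps are $\Omega(\phi_0^2)$. This gives $\phi=\Omega(\phi_0^2)$.}
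\end{theorem}

\begin{theorem}[Pruning {\cite[Theorem 1.3]{SW19}}]\label{thm:prune}
Let $X$ be a $\phi$-expander with $m$ edges that undergoes at most $\phi m/10$ edge deletions. A deterministic algorithm maintains a growing set $P$ of nodes such that, after $k$ deletions, $\vol(P)\le8k/\phi$ and the remaining edges induce a $\phi/6$-expander on the nodes outside $P$. Its total time is $O(k\phi^{-2}\log m)$.
\end{theorem}

\section{Resampling with per-key analysis}\label{sec:refresh}

In this section and the next, hypergraphs are unweighted and live on a set $U$ of \emph{keys}. Every key is in at most $\Delta$ hyperedges. Fix $\eps,\eta\in(0,1/2]$ and an integer $K\ge1$. Let $M$ be an upper bound on $|U|$, the number of hyperedges, $K$, $1/\eps$ and $1/\eta$. Set
\begin{equation}\label{eq:params}
\delta=\frac\eps4,\qquad \sigma=\frac{\eps}{4K},\qquad \theta=\frac{\eta}{36K},\qquad \rho=\frac{C\log^3(M/\theta)}{\theta^2},\qquad p=\frac\rho\Delta,
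\end{equation}
where $C$ is a large constant. We assume $\rho<\Delta$, since otherwise we can afford to keep every hyperedge.

We first split the energy among the keys. Given $x\in\R^U$, order the keys by decreasing $|x_v|$, breaking ties in a fixed way. Let $\lead(e)$ be the first key of $e$ in this order. For nonnegative weights $H$ on hyperedges, put
\[
H[x]=\sum_eH(e)g_e(x),\qquad H_v[x]=\sum_{e:\,\lead(e)=v}H(e)g_e(x).
\]
We identify a hypergraph $F$ with its indicator weights. Thus $F[x]=\sum_vF_v[x]$, and $g_e(x)\le4x_v^2$ whenever $\lead(e)=v$.

A fresh sample has small error even if the errors of different keys are not allowed to cancel.

\begin{lemma}[Sampling error, summed over keys]\label{lem:sample}
Fix a hypergraph $E$ and a function $f:E\to[0,1]$. Let $S$ be a $p$-sample of $E$, and define
\[
Z_v(x)=\sum_{e\in E:\,\lead(e)=v}f(e)\Big(\frac{\ind[e\in S]}p-1\Big)g_e(x).
\]
With probability at least $1-M^{-c}$,
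\begin{equation}\label{eq:good}
\sum_v|Z_v(x)|\le\theta\Delta\|x\|_2^2\qquad\text{for all }x\in\R^U .
\end{equation}
\end{lemma}

The proof is in Appendix~\ref{app:sample}. We call $S$ \emph{good} if \eqref{eq:good} holds. The rest of this section is deterministic, so it is unaffected by what the adversary knows.

\begin{definition}[Smooth refresh]\label{def:smooth}
Let $F'\subseteq F$, and let $H$ be weights supported on $F$. For rates $f:U\to[0,1]$, write $f(e)=\max_{v\in e}f(v)$. The rates are \emph{smooth} if
\begin{enumerate}
\item[(i)] $f(v)=1$ for every key $v$ of a hyperedge in $F\setminus F'$, and
\item[(ii)] for every key $v$, the set $B_v=\{e\ni v: f(e)>(1+\delta)f(v)+\sigma\}$ contains at most $2\theta\Delta$ hyperedges of $F'$ and has $H$-weight at most $2\theta\Delta$.
\end{enumerate}
Given a $p$-sample $S$ of $E=\{e\in F':f(e)>0\}$, the \emph{refresh} of $H$ is
\begin{equation}\label{eq:refresh}
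H'(e)=(1-f(e))H(e)+f(e)\frac{\ind[e\in S]}{p}.
\end{equation}
\end{definition}

By (i), $H'$ is supported on $F'$. We now bound the effect of a refresh on a single key.

\begin{lemma}[Deactivation error]\label{lem:step}
Consider a refresh with smooth rates, and fix $x$ and $v$. Let $\err_v=|H_v[x]-F_v[x]|$ and $\err'_v=|H'_v[x]-F'_v[x]|$. If $v$ is in a hyperedge of $F\setminus F'$, then $\err'_v=|Z_v(x)|$. Otherwise $F_v[x]=F'_v[x]$ and
\begin{equation}\label{eq:step}
\err'_v\le(1-f(v))\err_v+(\delta f(v)+\sigma)\big(F_v[x]+\err_v\big)+8\theta\Delta x_v^2+|Z_v(x)| .
\end{equation}
\end{lemma}

\begin{proof}
In the first case $f(e)=1$ for all $e\ni v$, so $H'_v[x]-F'_v[x]=Z_v(x)$.

In the second case $F$ and $F'$ have the same hyperedges at $v$. For each of them,
\[
H'(e)-1=(1-f(e))(H(e)-1)+f(e)\big(\ind[e\in S]/p-1\big).
\]
Multiply by $g_e(x)$ and sum over the hyperedges $e\in F$ with $\lead(e)=v$. This gives
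\[
H'_v[x]-F_v[x]=(1-f(v))\big(H_v[x]-F_v[x]\big)-\sum_e\big(f(e)-f(v)\big)\big(H(e)-1\big)g_e(x)+Z_v(x).
\]
We have $0\le f(e)-f(v)\le\delta f(v)+\sigma+\ind[e\in B_v]$. So the middle sum is a difference of two nonnegative sums, one weighted by $H$ and one by $F$. By (ii) and $g_e(x)\le4x_v^2$, each is at most
\[
(\delta f(v)+\sigma)\max\{H_v[x],F_v[x]\}+8\theta\Delta x_v^2 .
\]
Finally, $\max\{H_v[x],F_v[x]\}\le F_v[x]+\err_v$.
\end{proof}

\begin{corollary}[Total error]\label{cor:chain}
Start with weights $1/p$ on a good $p$-sample of a hypergraph, where $f\equiv1$. Apply at most $K$ refreshes, each with smooth rates and a good sample. Then the final weights $H$ and the final hypergraph $F$ satisfy
\[
|H[x]-F[x]|\le\eps F[x]+\eta\Delta\|x\|_2^2\qquad\text{for all }x .
\]
\end{corollary}

\begin{proof}
Fix $x$. Let $Z^{(i)}_v$ be the sampling error in step $i$, where step $0$ is the initial sample. Define $a_i=2\delta+2i\sigma$, so that $a_i\le\eps$ for $i\le K$, and define
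\[
b_{0,v}=|Z_v^{(0)}|,\qquad b_{i+1,v}=(1+\sigma)b_{i,v}+8\theta\Delta x_v^2+|Z_v^{(i+1)}| .
\]
We show by induction that after step $i$ every key satisfies $\err_v\le a_iF_v[x]+b_{i,v}$, where $F$ is the hypergraph at that step. This holds for $i=0$, and it holds in the first case of Lemma~\ref{lem:step}.

In the second case, substitute the inductive bound into \eqref{eq:step}. The coefficient of $b_{i,v}$ is $1-(1-\delta)f(v)+\sigma\le1+\sigma$. The coefficient of $F_v[x]$ is
\[
a_i-f(v)\big((1-\delta)a_i-\delta\big)+\sigma(1+a_i)\le a_i+2\sigma,
\]
because $2\delta\le a_i\le1$ and $\delta\le1/2$. This completes the induction.

Now sum over the keys. Since $(1+\sigma)^K\le2$ and all samples are good,
\[
\sum_vb_{i,v}\le2(K+1)\cdot9\theta\Delta\|x\|_2^2\le\eta\Delta\|x\|_2^2 .\qedhere
\]
\end{proof}

\section{Hypergraphs of Bounded Degree}\label{sec:basic}

\subsection{Basic robust sparsifier}

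We are given a hypergraph $F^0$ with $m$ hyperedges, which the adversary deletes one at a time. Let $F^t$ be the hypergraph after $t$ deletions. Choose an integer $b\ge2$ with $b^K>m$, and let
\[
J=\Big\lceil\frac{\log(1/\sigma)}{\log(1+\delta)}\Big\rceil=O\big(\eps^{-1}\log(2K/\eps)\big).
\]

Algorithm~\ref{alg:basic} computes rates in layers. Layer $0$ consists of the keys of recently deleted hyperedges. A key joins layer $j$ if too many of its hyperedges meet earlier layers. Its participation is counted both in the old sample and in a fresh \emph{probe} sample. The probe is needed because the adversary could aim only at hyperedges that were not sampled.

Refreshes are kept on a stack with positions $K-1,\dots,0$, where position $0$ is the newest. At time $t$, position $i$ accounts for the deletions in $(t_{i+1},t_i]$, where $t_i=b^i\lfloor t/b^i\rfloor$. A position is empty when this interval is empty.

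\begin{algorithm}[t]
\caption{Basic Robust Sparsifier}\label{alg:basic}
\DontPrintSemicolon
\SetKwProg{Fn}{function}{}{}
\Fn{\textnormal{\textsc{Refresh}}$(H,F',R_0)$}{
  \For{$j=1,\dots,J$}{
    $A_j\gets$ a $p$-sample of the hyperedges of $F'$ that meet $R_{j-1}$\tcp*{Probe}
    $c_v\gets|\{e\in\supp(H)\cup A_j:\ v\in e,\ e\cap R_{j-1}\ne\emptyset\}|$ for each key $v$\tcp*{Participation}
    $R_j\gets R_{j-1}\cup\{v:c_v\ge\theta\rho\}$\tcp*{Keys over budget}
  }
  $f(v)\gets(1+\delta)^{-\min\{j\,:\,v\in R_j\}}$ for $v\in R_J$, and $f(v)\gets0$ otherwise\;
  $S\gets$ a $p$-sample of the hyperedges of $F'$ that meet $R_J$\;
  Update $H$ by \eqref{eq:refresh}, and record the changes so that they can be undone\;
}
\BlankLine
$H\gets$ weight $1/p$ on a $p$-sample of $F^0$\tcp*{Initialization}
\For{each deletion $t=1,2,\dots$}{
  $i\gets$ the largest integer such that $b^i$ divides $t$\;
  Undo and remove the refreshes at positions $0,\dots,i$, newest first\;
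  $R_0\gets$ the keys of the hyperedges deleted at times in $(t_{i+1},t]$\;
  Run \textsc{Refresh}$(H,F^t,R_0)$ and store it at position $i$\;
}
\end{algorithm}

\begin{theorem}[Basic robust sparsifier guarantee]\label{thm:basic}
Against any adaptive adversary, with probability at least $1-M^{-c}$, Algorithm~\ref{alg:basic} has the following properties. After each deletion $t$, the weights $H$ are supported on at most $2(K+1)\rho|U|$ hyperedges of $F^t$, and
\[
|H[x]-F^t[x]|\le\eps F^t[x]+\eta\Delta\|x\|_2^2\qquad\text{for all }x\in\R^U .
\]
Initialization takes time $O((|U|+rm)\log M)$, and the amortized time per deletion is $b\,(rK\eta^{-1}\log M)^{O(J)}$.
\end{theorem}

\subsection{Analysis of the basic robust sparsifier}

We first specify how samples are drawn. Each key stores an array of its hyperedges in $F^0$. To sample the hyperedges that meet a set $R$, select each position in the array of each $v\in R$ with probability $p$, using geometric skips. Keep a selected hyperedge if it is still present and $v$ is its first key in $R$, in a fixed order of the keys. The result is a $p$-sample.

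\begin{claim}\label{cl:events}
With probability at least $1-M^{-c}$, the following hold throughout the execution.
\begin{enumerate}
\item[(a)] In every sample, each key is in at most $2\rho$ sampled hyperedges, and at most $2\rho$ positions are selected in each array.
\item[(b)] If a key is in more than $2\theta\Delta$ hyperedges of $F'$ that meet $R_{j-1}$, then at least $\theta\rho$ of them are in $A_j$.
\item[(c)] The initial sample and every sample $S$ are good.
\end{enumerate}
\end{claim}

\begin{proof}
Condition on the entire history before a sample is drawn. This fixes the hypergraph being sampled, its functions $g_e$, and the rates, and the sample uses new random bits. By Chernoff bounds, each instance of (a) fails with probability at most $e^{-\rho/3}$, and each instance of (b) with probability at most $e^{-\theta\rho/4}$. Lemma~\ref{lem:sample} gives (c). There are at most $1+m(J+1)=\poly(M)$ samples and $M$ keys, so a union bound applies when $C$ is large.
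\end{proof}

From now on we assume these events. The current weights always arise from the initial sample by the at most $K$ refreshes on the stack. By (a), each key is in at most $2(K+1)\rho$ hyperedges of $\supp(H)$, which proves the size bound. Also $H(e)\le1/p$ for every $e$, because \eqref{eq:refresh} is a convex combination.

\begin{claim}\label{cl:smooth}
The rates computed by \textsc{Refresh} are smooth.
\end{claim}

\begin{proof}
After the undo step, $H$ is supported on $F=F^{t_{i+1}}$. The set $R_0$ contains all keys of hyperedges in $F\setminus F^t$, which gives condition (i).

For (ii), let $j$ be the first index with $v\in R_j$, and let $j=J+1$ if there is none. If $j\le1$, then $(1+\delta)f(v)\ge1$ and $B_v$ is empty. Suppose $j\ge2$. A hyperedge $e\ni v$ that misses $R_{j-2}$ has $f(e)\le(1+\delta)^{-(j-1)}$. This bound equals $(1+\delta)f(v)$ if $j\le J$, and it is at most $\sigma$ if $j=J+1$. Hence every hyperedge of $B_v$ meets $R_{j-2}$.

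Since $v\notin R_{j-1}$, its counter in iteration $j-1$ was below $\theta\rho$. So $B_v$ contains fewer than $\theta\rho$ hyperedges of $\supp(H)$, and their weight is at most $\theta\rho/p=\theta\Delta$. By (b), $B_v$ contains at most $2\theta\Delta$ hyperedges of $F'$.
\end{proof}

Claims~\ref{cl:events} and~\ref{cl:smooth} let us apply Corollary~\ref{cor:chain} to the stack, which proves the error bound. It remains to bound the running time.

\begin{claim}\label{cl:time}
A call to \textsc{Refresh} takes time $|R_0|\,(rK\eta^{-1}\log M)^{O(J)}$.
\end{claim}

\begin{proof}
At most $2(K+2)\rho|R_{j-1}|$ hyperedges of $\supp(H)\cup A_j$ meet $R_{j-1}$. Each contributes to at most $r$ counters, and a new key of $R_j$ needs $\theta\rho$ contributions. Therefore
\[
|R_j|\le\Big(1+\frac{2(K+2)r}\theta\Big)|R_{j-1}| .
\]
We store $\supp(H)$ in incidence lists and touch only nonzero counters. Each iteration, and the final update of $H$, then takes $|R_J|\poly(r,K,\rho,\log M)$ time. The claim follows from \eqref{eq:params}.
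\end{proof}

During the first $t$ deletions, position $i$ is filled at most $t/b^i$ times, each time with $|R_0|\le rb^{i+1}$. Undoing a refresh costs no more than performing it. Summing Claim~\ref{cl:time} over the $K$ positions gives the amortized bound, and Theorem~\ref{thm:basic} follows. \qed

\section{Robust sparsifier for general hypergraphs}\label{sec:general}

The additive term in Theorem~\ref{thm:basic} can be charged to the energy when the hypergraph is an expander. We therefore partition $G$ into pieces that are certified by expanders, split the vertices of each piece into keys of bounded degree, and run Algorithm~\ref{alg:basic} on the resulting hypergraphs. The construction and its analysis are in Appendix~\ref{app:general}.

\begin{theorem}[General robust sparsifier guarantee]\label{thm:main}
Let $\eps,\gamma\in(0,1/2]$, let $K$ be an integer with $1\le K\le\lceil\log_2(T+1)\rceil$, and let $L=\log_2(nT/(\eps\gamma))$. There is an algorithm with the following guarantee against any adaptive adversary, with probability at least $1-(nT)^{-c}$. After every update it holds nonnegative weights $\tilde w$ on at most $n\gamma^{-2}\poly(r,L)\log(2W)$ hyperedges of $G$ such that, for all $x\in\R^n$,
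\[
\Big|\sum_e\tilde w_eg_e(x)-\sum_ew_eg_e(x)\Big|\le\eps\sum_ew_eg_e(x)+\gamma\,Q_G(x).
\]
Its amortized update time is $T^{1/K}\,(rL/\gamma)^{O(\eps^{-1}\log(2K/\eps))}$.
\end{theorem}

\begin{corollary}[Spectral and cut sparsifiers]
Let $T,W\le\poly(n)$ and $\eps\in[1/n,1/2]$. With high probability, an $\eps$-sparsifier with $n\eps^{-2}\poly(r,\log n)$ hyperedges can be maintained against an adaptive adversary in amortized time
\[
(r\eps^{-1}\log n)^{O(\eps^{-1}\log(\eps^{-1}\log n))} .
\]
For any constants $\eps,a>0$, it can also be maintained in amortized time $n^ar^{O(1)}$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} with $\psi_e=\diam_e$ and both error parameters equal to $\eps/2$. For the first bound take $K=\lceil\log_2(T+1)\rceil$. For the second, take a constant $K$ with $T^{1/K}=O(n^{a/2})$.
\end{proof}

The theorem also applies to a directed hyperedge $e$ with a tail set and a head set. Let $\psi_e(x)$ be the maximum of $(x_u-x_v)_+$ over $u$ in the tail and $v$ in the head, which satisfies \eqref{eq:adm}. Taking $\gamma=\eps/\beta$ preserves, within $1\pm2\eps$, every directed cut that carries at least a $1/\beta$ fraction of the weight of the undirected cut. Zhao \cite{Zha25} noted the lack of an adaptive algorithm for such balanced cuts in directed graphs.

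\section*{Conclusion}

Per-key participation budgets remain useful when the randomness is public, provided that keys are deactivated gradually. Several questions remain. Our exponent $(\log\log n)^2$ is the product of two quantities: the number of layers, and the logarithm of the growth per layer. Making either one constant would give polylogarithmic update time for fixed $r$ and $\eps$. We also do not know how to match the oblivious algorithms for large rank, where their size and time depend much more mildly on $r$. Finally, our time bounds are amortized, and we have not obtained a worst-case version.

\appendix

\section{Proof of the sampling bound}\label{app:sample}

We prove Lemma~\ref{lem:sample}. Write $\xi_e=f(e)(\ind[e\in S]/p-1)$. Let $q=\lceil\log_2(200/\theta)\rceil$ and $\Lambda=C'\log(M/\theta)$, where $C'$ is a large constant. By a Chernoff bound, with probability at least $1-M^{-c}/2$ every key is in at most $2\rho$ hyperedges of $S$. In that case
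\begin{equation}\label{eq:absdeg}
\sum_{e\ni v}|\xi_e|\le3\Delta\qquad\text{for every key }v .
\end{equation}
Let $[z]_j$ denote $z$ rounded toward zero to a multiple of $2^{-j}$, coordinate by coordinate. By \eqref{eq:adm},
\begin{equation}\label{eq:lip}
|g_e(y)-g_e(y')|\le8\|y-y'\|_\infty\qquad\text{for }y,y'\in[-1,1]^e .
\end{equation}

\textbf{A finite family of tests.} A \emph{test} of size $s\ge1$ consists of an index $j\in[q]$ and an ordered list of $s$ distinct keys. Each listed key $v$ has a value $y_v\in2^{-j}\mathbb Z\cap(-1,1)$ and a sign $\chi_v\in\{-1,0,1\}$. Put $y_v=0$ for unlisted keys. Let $\chi(e)$ be the sign of the first listed key in $e$, or $0$ if there is none. The value of the test is
\[
Y=\sum_{e\in E}\chi(e)\,\xi_e\,\big(g_e(y)-g_e([y]_{j-1})\big).
\]
Suppose that at most $d$ signs are nonzero. Then $Y$ is a sum of at most $d\Delta$ independent centered terms. By \eqref{eq:lip}, each is bounded by $A=8\cdot2^{-j}/p$ and has variance at most $pA^2$. Bernstein's inequality shows that, except with probability $2e^{-s\Lambda}$,
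\begin{equation}\label{eq:test}
|Y|\le\frac{8\cdot2^{-j}\Delta}{\rho}\Big(\sqrt{2\rho\Lambda ds}+\Lambda s\Big).
\end{equation}
There are at most $q(6\cdot2^qM)^s$ tests of size $s$. So with probability at least $1-M^{-c}/2$, inequality \eqref{eq:test} holds for all tests, with $d$ the number of nonzero signs and hence with any larger $d$. We assume this and \eqref{eq:absdeg}.

\textbf{Decomposing a vector.} Fix $x$. Keys with $x_v=0$ have $Z_v(x)=0$. For $k\in\mathbb Z$ and $j\in[q]$, let
\[
D_k=\{v:2^{k-1}\le|x_v|<2^k\},\qquad I_{k,j}=\{v:|x_v|\ge2^{k-j}\}\supseteq D_k .
\]
If $D_k\neq\emptyset$, define a test with index $j$ and value $Y_{k,j}$ as follows. List $I_{k,j}$ in the order that defines $\lead$. Let $\chi_v$ be the sign of $Z_v(x)$ for $v\in D_k$, and $0$ otherwise. Let $y_v=[x_v/2^k]_j$ if $|x_v|<2^k$, and $0$ otherwise.

The list is a prefix of the order, so $\chi(e)=\chi_{\lead(e)}$ if $\lead(e)\in D_k$, and $\chi(e)=0$ otherwise. In the first case $y$ agrees with $[x/2^k]_j$ on all of $e$, since unlisted keys round to zero, and $[x/2^k]_0$ vanishes on $e$. The differences in $Y_{k,1},\dots,Y_{k,q}$ therefore telescope to $g_e([x/2^k]_q)$. Using $g_e(x)=4^kg_e(x/2^k)$ together with \eqref{eq:absdeg} and \eqref{eq:lip}, we get
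\begin{equation}\label{eq:scale}
\sum_{v\in D_k}|Z_v(x)|\le4^k\Big(\sum_{j=1}^q|Y_{k,j}|+24\cdot2^{-q}\Delta|D_k|\Big).
\end{equation}

\textbf{Summing over scales.} We have
\[
\sum_k4^k|D_k|\le4\|x\|_2^2,\qquad\sum_k4^{k-j}|I_{k,j}|\le\tfrac43\|x\|_2^2 .
\]
The second bound follows by summing a geometric series for each key. By Cauchy--Schwarz,
\[
\sum_k4^k2^{-j}\sqrt{|D_k||I_{k,j}|}\le3\|x\|_2^2 .
\]
Insert \eqref{eq:test}, with $d=|D_k|$ and $s=|I_{k,j}|$, into \eqref{eq:scale} and sum over $k$:
\[
\sum_v|Z_v(x)|\le\Delta\|x\|_2^2\Big(24q\sqrt{\frac{2\Lambda}\rho}+\frac{22\cdot2^q\Lambda}\rho+96\cdot2^{-q}\Big).
\]
The last term in parentheses is less than $\theta/2$. Since $2^q\le400/\theta$, the first two sum to at most $\theta/2$ when the constant $C$ in \eqref{eq:params} is large. \qed

\section{Analysis of the general robust sparsifier}\label{app:general}

We prove Theorem~\ref{thm:main}. We first treat unit weights. Let $M=2^{C''L}$ for a large constant $C''$, and let $\phi=1/\poly(r,L)$ be the expansion given by Theorem~\ref{thm:decomp} for $\mu=1/(2r)$.

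\subsection{Maintaining the pieces}

\textbf{Building a batch.} The \emph{incidence graph} of a set $E$ of hyperedges has a node for each hyperedge and for each vertex that they cover. It has an edge $(v,e)$ whenever $v\in e$. Apply Theorem~\ref{thm:decomp} to this graph, so that at most $|E|/2$ edges cross between clusters.

The hyperedges that lie in a cluster together with all of their vertices form a \emph{piece}. The \emph{certificate} of the piece is the expander $X$ induced by that cluster. We repeat the process on the remaining hyperedges, of which there are at most $|E|/2$. The pieces from all rounds form a \emph{batch}. There are at most $1+\log_2T$ rounds, and the certificates of one round are node-disjoint.

\textbf{Insertions.} We count all insertions, including the reinsertions described below. Consider insertion number $s$, and let $2^i$ be the largest power of two dividing $s$. We destroy batches $0,\dots,i-1$. We then build batch $i$ from the new hyperedge and the hyperedges that were currently in their pieces. Thus batch $i$ starts with at most $2^i$ hyperedges, and at most $1+\log_2s$ batches exist at once.

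\textbf{Deletions.} A deleted hyperedge leaves its piece, and its incidence edges are deleted from all existing certificates. Each certificate $X$ runs the algorithm of Theorem~\ref{thm:prune}. Let $X'$ be its current pruned subgraph, and let $d_v$ be the initial degree of a vertex $v$ in $X$.

We \emph{retire} $v$ from the piece once $\deg_{X'}(v)<d_v/2$, where pruned vertices have degree zero. All hyperedges of the piece that contain $v$ are then \emph{evicted}. If a deletion would exceed the limit in Theorem~\ref{thm:prune}, we evict the whole piece and discard its certificate. Evicted hyperedges are reinserted before the update ends. They are still hyperedges of $G$, so we leave their incidence edges in the certificates. In particular, evictions do not trigger further evictions.

\begin{claim}\label{cl:evict}
The first $t$ updates cause $t\poly(r,L)$ insertions and evictions, and at most $O(L)$ batches exist at once. Maintaining the pieces takes time $t\poly(r,L)$.
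\end{claim}

\begin{proof}
After $k$ deletions in a certificate, the sum of its degrees has dropped by at most $2(k+\vol(P))\le18k/\phi$. So its retired vertices satisfy $\sum d_v\le36k/\phi$. A vertex $v$ is in at most $d_v$ hyperedges of the piece, so this also bounds the evictions due to retirement. Discarding a certificate evicts at most $10k/\phi$ more, where $k$ includes the last deletion.

Let $s$ be the total number of insertions. One deletion from $G$ removes at most $r(1+\log_2T)(1+\log_2s)$ edges from certificates. Hence
\[
s\le t+\frac{46}\phi\,t\,r(1+\log_2T)(1+\log_2s).
\]
This gives $\log s=O(L)$ and $s\le t\poly(r,L)$. The batches built so far have total size at most $s(1+\log_2s)$. The time bound now follows from Theorems~\ref{thm:decomp} and~\ref{thm:prune}.
\end{proof}

\begin{claim}\label{cl:poincare}
There is $\kappa=\poly(r,L)$ with the following property. At any time, and for any $x$, there are numbers $\bar x_X$ such that
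\[
\sum_X\ \sum_{v\in X\text{ not retired}}d_v(x_v-\bar x_X)^2\le\kappa\,Q_G(x).
\]
\end{claim}

\begin{proof}
Extend $x$ to the incidence graph by giving each node $e$ the value of one vertex of $e$. An edge $(v,e)$ then has squared difference at most $\diam_e(x)^2$. Each $X'$ is a $\phi/6$-expander, and a vertex that is not retired has $d_v\le2\deg_{X'}(v)$. By \eqref{eq:cheeger}, the inner sum is at most
\[
\frac{144}{\phi^2}\sum_{(v,e)\in X'}\diam_e(x)^2 .
\]
Every edge of $X'$ belongs to a current hyperedge of $G$. Each hyperedge has at most $r$ incidence edges, and each of these lies in $O(L^2)$ certificates. So $\kappa=O(rL^2/\phi^2)$ suffices.
\end{proof}

\subsection{From vertices to keys}

When a piece is created, we assign each of its hyperedges $e$ a \emph{class} $\Delta$. This is the largest power of two that is at most $\min_{v\in e}d_v$. For each class $\Delta$ and vertex $v$, divide the hyperedges of that class at $v$ into as few groups of size at most $\Delta$ as possible. Each group is a \emph{key} of $v$.

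Replace every vertex of a hyperedge by the key that holds that hyperedge. Each class becomes a hypergraph of degree at most $\Delta$ on its keys, and from then on it only loses hyperedges. We run Algorithm~\ref{alg:basic} on it with
\[
\eta=\frac{\gamma}{6\kappa},\qquad b=\lfloor T^{1/K}\rfloor+1 .
\]
If $\Delta\le\rho$ we keep the whole class instead. The output is the union of the weights of all these instances.

\textbf{Accuracy.} Let $m_{v,\Delta}$ be the initial number of hyperedges of class $\Delta$ at $v$, and let $k_{v,\Delta}=\lceil m_{v,\Delta}/\Delta\rceil$ be the number of its keys. Only classes $\Delta\le d_v$ occur at $v$, so
\begin{equation}\label{eq:keys}
\sum_\Delta\Delta\,k_{v,\Delta}\le\sum_{\Delta\le d_v}(m_{v,\Delta}+\Delta)\le3d_v .
\end{equation}
Fix $x$. In the piece certified by $X$, give each key of $v$ the value $x_v-\bar x_X$ if $v$ is not retired, and $0$ otherwise. No current hyperedge of the piece contains a retired vertex, and $g_e$ ignores constant shifts. So every current hyperedge $e$ has energy $g_e(x)$ on these key values.

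Apply Theorem~\ref{thm:basic} to every instance and add the results. By \eqref{eq:keys} and Claim~\ref{cl:poincare}, the total error is at most
\begin{equation}\label{eq:unit}
\eps\sum_eg_e(x)+3\eta\kappa\,Q_G(x)=\eps\sum_eg_e(x)+\frac\gamma2\,Q_G(x).
\end{equation}

\textbf{Size.} Consider a piece whose certificate has $n_X$ vertices, of which $n_\Delta$ have $d_v\in[\Delta,2\Delta)$. Every hyperedge of class $\Delta$ contains one of these $n_\Delta$ vertices. The class therefore has at most $2\Delta n_\Delta$ hyperedges and at most $2rn_\Delta+n_X$ keys. Summing over the $O(L)$ classes gives $O((r+L)n_X)$ keys.

Each vertex is in $O(L^2)$ certificates, so there are $n\poly(r,L)$ keys in all. Each key accounts for at most $2(K+1)\rho=\gamma^{-2}\poly(r,L)$ hyperedges of the output.

\textbf{Time.} By Claim~\ref{cl:evict}, during $t$ updates the instances have total initial size $t\poly(r,L)$ and receive $t\poly(r,L)$ deletions. Removing an instance from the output is charged to its creation. Since $K=O(L)$ and $1/\eta=\poly(r,L)/\gamma$, Theorem~\ref{thm:basic} gives amortized time $T^{1/K}(rL/\gamma)^{O(J)}$, as required.

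\textbf{Probability.} For large $C''$, the number $M$ bounds the sizes and parameters of all instances. It also bounds the number of instances and decompositions created before a first failure. Each of them uses fresh randomness and fails with probability at most $M^{-c-1}$, conditioned on the history at its creation. A union bound gives total failure probability at most $(nT)^{-c}$.

\textbf{Weights.} Run a separate copy of the algorithm for each range $w_e\in[2^a,2^{a+1})$ that occurs. In that copy use the functions $\psi_e\sqrt{w_e/2^{a+1}}$, which satisfy \eqref{eq:adm}. If the copy gives $e$ the weight $H(e)$, output $\tilde w_e=H(e)w_e$. Multiply \eqref{eq:unit} by $2^{a+1}$, use $2^{a+1}\le2w_e$, and sum over $a$. This gives the error bound of Theorem~\ref{thm:main}. The size grows by a factor $O(\log(2W))$. Each update reaches only one copy, so the time and probability bounds are unchanged. \qed

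\end{document}
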